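\documentclass[11pt]{article}

\usepackage{amssymb,amsmath}

\title{Random and deterministic exponents agree for long words
in a rich family of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\def\eproof{\ {\bf QED}\medskip}
\def\pf{\noindent{\bf Proof.}\ }
\def\step#1{\medskip\noindent{\bf #1}\ }
\def\eps{\epsilon}
\def\Diff{{\rm Diff}}
\def\fr{{\rm fr}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\CM{{\mathcal M}}

\begin{document}

\maketitle

\begin{abstract}
We compare the random Lyapunov exponent of an $SO(3)$-invariant measure
on the area-preserving diffeomorphisms of the $2$-sphere with the
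exponents of individual maps. Burns, Pugh, Shub and Wilkinson asked
whether this invariance bounds the mean deterministic exponent from below
by a multiple of the random one. Ledrappier, Shub, Sim\'o and Wilkinson
showed that no universal multiple will do.

We prove that after convolution the two exponents agree, up to an error
that tends to zero faster than any power of the number of factors. In
particular, let $f$ be any area- and orientation-preserving $C^4$
diffeomorphism that is not a rotation. For large $n$ and most choices of
rotations $g_1,\dots,g_n$, the single map $g_nf\cdots g_1f$, iterated
without noise, has a positive exponent on most of the sphere. Its metric
entropy is asymptotic to $n$ times the random exponent. No genericity,
strong stretching or explicit formula for $f$ is assumed.
\end{abstract}

\section{Introduction}\label{S=intro}

A composition of independently chosen area-preserving maps usually has a
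positive Lyapunov exponent, and the exponent can often be written down.
For the iterates of one map, positivity on a set of positive area is
rarely known, although computer pictures suggest that it is the rule. The
program of \cite{BPSW,LSSW} is to deduce the second kind of statement
from the first by averaging over a sufficiently rich family. Here we
carry this out for finite-dimensional families built from an arbitrary
map of the sphere.

Let $\mu$ be normalized area on the unit sphere $S^2\subset\RR^3$, and let
$\Diff^4_\mu(S^2)$ be the group of $C^4$ diffeomorphisms preserving $\mu$
and the orientation. For $f$ in this group put
$$\lambda_1(x,f)=\lim_{k\to\infty}\frac1k\log\|T_xf^k\|,\qquad
\lambda(f)=\int\lambda_1(x,f)\,d\mu(x).$$
By Pesin's formula \cite{Pe}, $\lambda(f)$ is the metric entropy
$h_\mu(f)$. A probability measure $\nu$ on the group has an {\em average
exponent} and a {\em random exponent},
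$$\Lambda(\nu)=\int\lambda(f)\,d\nu(f),\qquad
R(\nu)=\lim_{k\to\infty}\frac1k\,\EE\int\log\|T_x(f_k\cdots f_1)\|\,d\mu(x),$$
where the $f_i$ are independent with law $\nu$.

Call $\nu$ {\em rich} if it is invariant under $f\mapsto g\circ f$ for
all $g\in SO(3)$, it is not concentrated on $SO(3)$, and the $C^4$ norms
of $f^{\pm1}$ are bounded on its support. The basic example is Haar
measure on a coset $SO(3)f$, where $f$ is not a rotation. A rich measure
has $R(\nu)>0$.

\begin{quest}[\cite{BPSW,LSSW}]\label{Q}
Does richness imply $\Lambda(\nu)>0$? Does it imply
$\Lambda(\nu)\ge CR(\nu)$ for a universal $C>0$, or even for $C=1$?
\end{quest}

The model is linear. Dedieu and Shub \cite{DeSh} proved the inequality
with $C=1$ for unitarily invariant measures on matrices, and for
rotation-invariant measures on $SL(2,\RR)$ there is equality
\cite{DeSh,AvBo}; see \cite{Pa} for a survey. For diffeomorphisms,
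\cite[Section 7]{LSSW} shows that the cosets of weak twists violate the
inequality for every $C>0$.

We show that the equality of the linear case returns, asymptotically, when
the measure is convolved with itself. Let $\nu^{*n}$ be the law of
$f_n\circ\cdots\circ f_1$. It is again $SO(3)$-invariant, and
$R(\nu^{*n})=nR(\nu)$. In the basic example it is carried by the compact
$3n$-parameter family $\{g_nf\cdots g_1f\mid g_i\in SO(3)\}$.

\begin{theorem}\label{T=mean}
For every rich $\nu$ there is $c>0$ such that, for all large $n$,
$$|\Lambda(\nu^{*n})-R(\nu^{*n})|\le e^{-cn^{1/100}}.$$
\end{theorem}

Thus both parts of Question~\ref{Q} have an affirmative answer, with any
$C<1$, for all high convolution powers of a rich measure. The conclusion
holds for individual maps as well.

\begin{theorem}\label{T=sea}
For every rich $\nu$ and $\eps>0$ there is $c>0$ such that, for all large
$n$, the maps $F$ with
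$$\mu\{x\mid |\lambda_1(x,F)-nR(\nu)|>\eps n\}\le e^{-cn^{1/100}}$$
form a set of $\nu^{*n}$-measure at least $1-e^{-cn^{1/100}}$.
\end{theorem}

The Borel--Cantelli lemma and Pesin's formula give the following.

\begin{cor}\label{C=lln}
If $f_1,f_2,\dots$ are independent with a rich law $\nu$, then almost
surely
$$\frac1n\,h_\mu(f_n\circ\cdots\circ f_1)\to R(\nu)>0.$$
In particular, every semigroup in $\Diff^4_\mu(S^2)$ that properly
contains $SO(3)$ contains maps of positive metric entropy.
\end{cor}

This is a nonlinear counterpart of the law of large numbers for the
spectral radius of random matrix products \cite{Gu,AoSe}. It applies, for
example, to the twists of \cite{LSSW}, however weak. We do not settle
the first part of Question~\ref{Q} for $n=1$.

Earlier results are of three kinds. Lower bounds for exponents are known
when fresh noise is added at every step \cite[Section 8]{LSSW},
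\cite{BXY}. Berger and Turaev \cite{BeTu} create positive metric entropy
by a specially designed perturbation. Most recently, OpenAI \cite{OAI}
proved that the standard map has positive metric entropy at all large
parameters, and Slijep\v{c}evi\'c \cite{Sl} showed that this entropy is
$\log k+O(1)$ at parameter $k$. Their proofs use the formula for the map
and the fact that its derivative grows at nearly the largest possible
rate. Neither is available here. Nor is there fresh noise, since each
factor of $F$ is reused forever.

We use no theorem from \cite{OAI,Sl}, but we owe them the plan of the
proof. Its two inputs, that long cancellations of the derivative are rare
and that past and future are nearly independent across a hyperbolic
stretch, come from \cite{OAI}. So does the idea of excluding cancellations
by comparing a pole with a polynomial at many nested scales. Closing the
argument with a quadratic inequality appears in \cite{Sl}. There are two
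new points. First, we exclude cancellations for an arbitrary $f$ by moving
the rotations, through a dichotomy for a Melnikov vector. Second, we prove
independence for past and future events of unrelated lengths, which
reduces the multiscale analysis to a short induction.

Section~\ref{S=back} treats what happens within one period, where the
factors are independent. In Section~\ref{S=frame} we state the two inputs
and deduce the theorems. The inputs are proved in Sections~\ref{S=prod}
and~\ref{S=turn}.

\section{Background on one period}\label{S=back}

Fix a rich $\nu$ and write $\chi=R(\nu)$. The letter $C$ and the symbol
$O(\cdot)$ refer to constants depending only on $\nu$. We fix $\eps>0$,
small in terms of these constants, and then take $n$ large. The letter
$c$ denotes positive constants that may depend on $\nu$ and $\eps$. Put
$$m=\log n,\qquad K=n^{1/100},\qquad \eta=n^{-9/10},\qquad\delta=n^{-5}.$$
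Times are integers, and we ignore rounding. For times, $[a,b]$ is the set
of those between $a$ and $b$, in either order.

\subsection{Words and solutions}

Let $f_1,\dots,f_n$ have law $\nu$ and let $g_1,\dots,g_n$ have Haar law,
all independent. Extend the {\em word} $h_t=g_tf_t$ periodically to
$t\in\ZZ$. Then $F=h_n\cdots h_1$ has law $\nu^{*n}$. Orbits are written
$x_t=h_t(x_{t-1})$. Let $\PP$ be the joint law of the word and of an
independent point $x_0$ with law $\mu$. It is invariant under shifts of
time, and every $x_t$ is independent of the word.

For a fixed word, $(x,t)\mapsto(h_{t+1}x,t+1)$ preserves the natural
probability on $S^2\times\ZZ/n\ZZ$. A shift-invariant rule selecting a set
$Y$ of times along each orbit defines a subset of this space. We call its
measure the {\em frequency} $\fr(Y)$. Note that $\EE\,\fr(Y)=\PP(0\in Y)$.
Say that $t$ is {\em $\alpha$-clear} of $Y$, where $0<\alpha\le1$, if
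$$|Y\cap[t-l,t+l]|\le\alpha l\quad\hbox{for all }l\ge0.$$
By the maximal inequality, the other times have frequency at most
$C\fr(Y)/\alpha$. If $Y$ is finite, they number at most $C|Y|/\alpha$.

Let $A_{a,b}$ be the derivative along the orbit from time $a$ to time $b$,
and let $G(a,b)=\log\|A_{a,b}\|=G(b,a)$. A {\em solution} is a sequence
$w_t=A_{0,t}w_0\ne0$. Write $\omega$ for the area form. For $w\in T_xS^2$
put $\hat w=w/|w|$, $w^\perp=x\times w$ and $w^*=w^\perp/|w|^2$.

Given a solution $w$, preservation of area gives
$A_{t,t+1}w_t^*=w_{t+1}^*+\beta_tw_{t+1}$. Here
$\beta_t=\beta_t^w=B_{t+1}(\hat w_t)/|w_t|^2$, and $B_t$ is a function on
the unit tangent bundle, of bounded $C^3$ norm, that depends only on
$f_t$. Hence the solutions $u$ with $\omega(w,u)=1$ are
\begin{equation}\label{e=wr}
u_t=w_t^*+\tau_tw_t,\qquad\tau_{t+1}=\tau_t+\beta_t,
\end{equation}
and
\begin{equation}\label{e=norm}
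\|A_{a,b}\|\le C|w_a||w_b|\sum_{t\in[a,b]}|w_t|^{-2}.
\end{equation}

Call $w$ {\em $\eps$-regular at $t$} on an interval $I\ni t$ if
$$\bigl|\log(|w_l|/|w_t|)-\chi(l-t)\bigr|\le\eps(m+|l-t|)\qquad(l\in I).$$
If $w$ is $O(\eps)$-regular at $0$ on $[0,k]$, and $u$ is the solution
with $u_k=w_k^*$, then (\ref{e=wr}) and (\ref{e=norm}) give, for
$0\le l\le l'\le k$,
\begin{equation}\label{e=reg}
1\le|u_l||w_l|\le e^{O(\eps)(m+l)},\qquad
\|A_{l,l'}\|\le e^{O(\eps)(m+l)}|w_{l'}|/|w_l|.
\end{equation}

Fix a measurable unit vector field on $S^2$. The solution {\em started at
$a$} is the one that agrees with this field at time $a$.

\begin{lemma}\label{l=iid}
Let $w$ be started at $a$. Given $x_a$, the vectors $\hat w_t$,
$a<t\le a+n$, are independent and uniform on the unit tangent bundle, and
they are independent of the $f_t$. The increments
$\log(|w_{t+1}|/|w_t|)$, $a<t<a+n$, are independent and bounded, with
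mean $\chi>0$.
\end{lemma}

\pf The group $SO(3)$ acts simply transitively on unit tangent vectors,
and $\hat w_t$ is the image under $g_t$ of a vector independent of $g_t$.
This gives the independence. Applied to two orthogonal vectors and an
infinite independent sequence of maps, it identifies the mean with
$R(\nu)$. The mean of $|T_xf\,\zeta|^{-2}$ over unit vectors $\zeta$ at $x$
is $1$. So Jensen's inequality gives $\chi>0$ unless $f$ is almost surely
an isometry, as in \cite[Proposition 2.2]{LSSW}.\eproof

By Hoeffding's inequality, for fixed $t$ and $I\subset[a,a+n]$, this
solution is $\eps$-regular at $t$ on $I$ with probability $1-o(1)$. The
same is true with any fixed fraction of $\eps$.

\subsection{Folds}

A fold will be a time at which the expanded curve arriving from the past
is nearly tangent to the direction contracted in the future, and has a
different curvature.

Fix a time $j$. For a unit tangent vector $\zeta$, let $v$ be the solution,
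along the orbit of its base point, with $v_j=\zeta^\perp$. Put
$$\sigma(\zeta)=\sum_{j\le t<j+K^3}\beta_t^v.$$
By (\ref{e=wr}), $\zeta+\sigma(\zeta)\zeta^\perp$ spans the line that
becomes orthogonal to $v$ at time $j+K^3$. The function $\sigma$ is even,
and its $C^2$ norm is at most $e^{CK^3}$.

Now let the orbit, a solution $w$, and possibly the rotations
$g=(g_1,\dots,g_n)$ depend on a parameter. The angular velocity
$\psi_t=\hat w_t'\cdot\hat w_t^\perp$ satisfies
\begin{equation}\label{e=ang}
\psi_{t+1}=\frac{|w_t|^2}{|w_{t+1}|^2}\,\psi_t+\Theta_{t+1}(\hat w_t)[x_t']+O(|g'|).
\end{equation}
Here $\Theta_t(\zeta)$ is a linear form, Lipschitz and even in $\zeta$,
that depends only on $f_t$. Thus the image at time $j$ of the great circle
tangent to $w_{j-K^4}$ has geodesic curvature
\begin{equation}\label{e=curv}
\kappa(w)=\sum_{j-K^4\le t<j}\frac{|w_{t+1}|^2|w_t|}{|w_j|^3}\,
\Theta_{t+1}(\hat w_t)[\hat w_t].
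\end{equation}
Let $\dot\sigma(w)$ be the derivative of $\sigma$ at $\hat w_j$ when the
base point has velocity $\hat w_j$ and the vector has angular velocity
$\kappa(w)$.

\begin{definition}
Let $w$ be the solution started at $j-K^4$, and let $v_j=\hat w_j^\perp$.
The time $j$ is a {\em fold} if
\begin{itemize}
\item[(F1)] $w$ is $\eps$-regular at $j$ on $[j-K^4,j]$;
\item[(F2)] $v$ is $\eps$-regular at $j$ on $[j,j+K^3]$;
\item[(F3)] $\eta\le|\sigma(\hat w_j)|\le2\eta$;
\item[(F4)] $|\dot\sigma(w)|\ge c_0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{l=foldprob}
There is $c_0>0$, depending only on $\nu$, such that, given $x_{j-K^4}$,
the time $j$ is a fold with probability at least $c\eta$.
\end{lemma}

\pf Three objects are independent: the past data $(\hat w_t,f_{t+1})$ for
$j-K^4\le t<j$, the vector $\hat w_j$, and the factors $h_t$ for
$j<t\le j+K^3$. Condition (F1) and $\kappa(w)$ depend only on the first.
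Conditions (F2), (F3) and the differential of $\sigma$ depend only on the
other two.

With probability $1-o(1)$, the point $x_j$ and the later factors admit a
solution that is $\eps/C$-regular at $j$ on $[j,j+K^3]$. Fix such data, and
let $u$ be the contracted solution in (\ref{e=reg}). If a unit vector
$\zeta$ makes an angle at most $\pi/4$ with $u_j$, then
$|\omega(v,u)|\ge|u_j|/\sqrt2$ for $v_j=\zeta^\perp$. So (\ref{e=reg}) gives
(F2). The line that becomes orthogonal to $v$ is contracted by a factor at
least $|v_{j+K^3}|$. It is therefore within $e^{-\chi K^3}$ of the line of
$u_j$, and it turns with speed at most $e^{-\chi K^3}$ as $\zeta$ turns.
Hence, with probability at least $c\eta$, (F2) and (F3) hold and the
derivative of $\sigma$ along the fiber has modulus at least $1/2$.

The last term $b$ of (\ref{e=curv}) is the curvature of the image under
$f_j$ of the great circle tangent to $\hat w_{j-1}$. It does not vanish
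almost surely. Indeed, a diffeomorphism taking great circles to great
circles has the form $x\mapsto Ax/|Ax|$, by the fundamental theorem of
projective geometry. Its Jacobian is $\det A/|Ax|^3$, so it preserves area
only if it is an isometry. Choose $c_0$ so that $|b|\ge2c_0$ with positive
probability.

Replacing $\hat w_{j-1}$ by $-\hat w_{j-1}$ in the past data preserves
their law, condition (F1), and the other terms of (\ref{e=curv}). It
changes $b$ to $-b$, and so changes $\dot\sigma$ by at least $|b|$. When
$|b|\ge2c_0$, one of the two signs therefore gives (F4). Since (F1) has
probability $1-o(1)$, the lemma follows.\eproof

\subsection{Good times}

Call $t$ {\em hyperbolic} if some solution is $\eps$-regular at $t$ on
$[t-K^3,t+K^3]$.

\begin{definition}
A time $t$ is {\em good} if
\begin{itemize}
\item[(G1)] $|G(a,b)-\chi(b-a)|\le\eps(b-a)$ whenever
$a,b\in[t-n/4,t+n/4]$ and $b-a\ge K$;
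\item[(G2)] $[t,t+n/100]$ contains a fold and a hyperbolic time.
\end{itemize}
Otherwise it is {\em bad}.
\end{definition}

\begin{prop}\label{P=bad}
$\PP(0\hbox{ is bad})\le e^{-cK}$.
\end{prop}

\pf For (G1), apply Hoeffding's inequality to two orthogonal solutions on
each of the fewer than $n^2$ intervals. For (G2), place $n^{0.95}$ disjoint
windows of length $K^4+K^3$ in $[0,n/100]$. Given what precedes it, each
window contains a fold with probability at least $c\eta$, and a hyperbolic
time with probability at least $1/2$. So (G2) fails with probability at
most $e^{-cn^{0.05}}$.\eproof

\section{A framework for all times}\label{S=frame}

\subsection{Loops}

An interval $[a,b]$ is a {\em loop} if $b-a\ge n/4$ and
$G(a,b)\le\chi(b-a)/4$. For an interval $J$, let $Y_J$ be the set of times
in $J$ that are bad or lie in a loop contained in $J$. Growth is lost only
on this set.

\begin{lemma}\label{l=growth}
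Let $v$ be a solution, and let $|v_t|$ attain its minimum over $J$ at
$t_*$. If $b\in J$ and $a\in[t_*,b]$, then
$$\Bigl|\log\frac{|v_b|}{|v_a|}-\chi|b-a|\Bigr|
\le2\eps|b-a|+C_0K^2+C_0|Y_J\cap[a,b]|,$$
where $C_0$ depends only on $\nu$. Moreover, for all $a\le b$,
\begin{equation}\label{e=G}
|G(a,b)-\chi(b-a)|\le C\eps(b-a)+CK^2+C|Y_{[a,b]}|.
\end{equation}
\end{lemma}

\pf By symmetry assume $t_*\le a\le b$. Call $t\ge t_*$ in $J$ a {\em
record} if $|v_t|\le|v_k|$ for all later $k\in J$. Both $t_*$ and the right
endpoint of $J$ are records. If $t$ is a record and $k>t$, then
(\ref{e=norm}) gives
\begin{equation}\label{e=rec}
G(t,k)\le\log(|v_k|/|v_t|)+\log(C(k-t)).
\end{equation}
If $k$ is the next record, then $|v_k|\le|v_{t+1}|\le C|v_t|$, so
$G(t,k)\le\log(C(k-t))$. When $k-t\ge K$, the interval $[t,k]$ is therefore
a loop or, by (G1), consists of bad times.

So every $t\ge t_*$ in $J\setminus Y_J$ is preceded by a record at
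distance less than $K$. If $t+K^2\in J$, then (\ref{e=rec}) and (G1) give
$$\bigl|\log(|v_{t+K^2}|/|v_t|)-\chi K^2\bigr|\le2\eps K^2.$$
Walk from $a$ towards $b$, taking a step of length $K^2$ from each time
outside $Y_J$ and a step of length $1$ from each time in $Y_J$. Stop within
$K^2$ of $b$. Adding the errors proves the first assertion. The same walk
proves the upper bound in (\ref{e=G}).

For the lower bound, note that the unit vectors $v_a$ with
$|A_{a,t}v_a|\le\theta$ have angular measure $O(\theta)$ for each $t$. So
there is a solution with $|v_t|\ge|v_a|/(C(b-a+1))$ on $J=[a,b]$. The first
assertion on $[a,t_*]$ bounds $t_*-a$ by $C(\log(b-a+1)+K^2+|Y_J|)$. The
first assertion on $[t_*,b]$ then finishes the proof.\eproof

\subsection{Two estimates}

The simplest way to form a loop is to expand and then retrace the
expansion.

\begin{definition}
Time $0$ is a {\em turn of depth $d$} if there are a solution $u$ and a
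set $Y\subset[-d,d]$, containing the bad times of $[-d,d]$, such that
$|Y|\le n^{-4}d$ and
\begin{equation}\label{e=turn}
\Bigl|\log\frac{|u_a|}{|u_b|}-\chi|b-a|\Bigr|
\le2\eps|b-a|+C_0K^2+C_0|Y\cap[a,b]|
\end{equation}
whenever $|b|\le d$ and $a\in[0,b]$. Turns at other times are defined by
shifting.
\end{definition}

\begin{prop}\label{P=turn}
For $d\ge n^9$, $\ \PP(0\hbox{ is a turn of depth }d)\le e^{-cd/n^3}$.
\end{prop}

Let $Y^N$ be the set of times that are bad or lie in a loop of length at
most $N$, and let $y_N=\fr(Y^N)$. Call a time {\em crowded} if it is not
$\delta$-clear of the bad times. Let $H_N^\pm$ be the set of hyperbolic,
uncrowded times $t$ such that, for some $1\le d\le N$, the loops contained
in $[t,t\pm d]$ cover more than $\delta d$ times.

\begin{prop}\label{P=prod}
For every word and every $N$, $\ \fr(H_N^+\cap H_N^-)\le n^Cy_N^2$.
\end{prop}

These propositions are proved in Sections~\ref{S=turn} and~\ref{S=prod},
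respectively. The next lemma shows that together they account for every
loop.

\begin{lemma}\label{l=tri}
There is $c_1>0$ such that every loop $I$ of length $\ell\le N+1$ satisfies
one of the following:
\begin{enumerate}
\item $\ell\le n^{10}$ and $I$ contains a bad time;
\item $\ell>n^{10}$ and $I$ contains a turn of depth $\lfloor c_1\ell\rfloor$;
\item at least $n^{-7}\ell$ times of $I$ are crowded or lie in
$H_N^+\cap H_N^-$.
\end{enumerate}
\end{lemma}

\pf We use the avalanche principle \cite[Proposition 2.2]{GoSc}. It says
that if $A_1,\dots,A_p\in SL(2,\RR)$ satisfy $\|A_i\|\ge M>p$ and
$\|A_{i+1}A_i\|>M^{-1/2}\|A_{i+1}\|\|A_i\|$, then
$$\log\|A_p\cdots A_1\|=\sum_{i=1}^{p-1}\log\|A_{i+1}A_i\|
-\sum_{i=2}^{p-1}\log\|A_i\|+O(p/M).$$
Suppose $\ell\le n^{10}$ and $I=[a,b]$ has no bad time. Cut $I$ into pieces
of length between $K$ and $2K$. By (G1) the principle applies and gives
$G(a,b)\ge(\chi-C\eps)\ell$, which is impossible for a loop.

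Now let $\ell>n^{10}$. We may assume that some time of $I$ is uncrowded, so
that $I$ has at most $\delta\ell$ bad times. Let $s$ be the last time in
$[a,b-1]$ such that the loops in $[a,s]$ cover at most $\delta\ell$ times.
Let $s'$ be the first time in $[a+1,b]$ such that the loops in $[s',b]$
cover at most $\delta\ell$ times.

Suppose $s'>s+\delta\ell$. Every hyperbolic uncrowded time strictly between
$s$ and $s'$ lies in $H_N^+\cap H_N^-$. By (G2), every block of $n$
consecutive times contains a bad time or a hyperbolic one. Bad times are
crowded, so case 3 holds.

Otherwise put $s''=\max(s,s')\le s+\delta\ell$. The sets $Y_{[a,s]}$ and
$Y_{[s'',b]}$ have at most $2\delta\ell$ elements each. By (\ref{e=G}), one
of $G(a,s)$ and $G(s,b)$ is at least $0.45\chi\ell$. Let $u_s$ be the unit
vector most contracted on that side. As $G(a,b)\le\chi\ell/4$, both $|u_a|$
and $|u_b|$ are at most $e^{-\chi\ell/5}$. The minima of $|u|$ on $[a,s]$
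and on $[s'',b]$ are therefore attained at distance at least $c_1\ell$ from
$s$. Lemma~\ref{l=growth} gives (\ref{e=turn}) around $s$, with $Y$ the part
of $Y_{[a,s]}\cup[s,s'']\cup Y_{[s'',b]}$ within $c_1\ell$ of $s$. This set
has $O(\delta\ell)$ elements, so case 2 holds.\eproof

\subsection{Proofs of the theorems}

Lemma~\ref{l=tri}, the maximal inequality and Proposition~\ref{P=prod}
give, for every word and every $N\ge0$,
$$y_{N+1}\le\gamma+n^Cy_N^2,\qquad
\gamma=n^Cy_0+C\sum_{d\ge n^9}d\cdot\fr(\hbox{turns of depth }d).$$
Here $y_0\le\gamma$ is the frequency of bad times. If $4n^C\gamma\le1$,
induction gives $y_N\le2\gamma$ for all $N$. Propositions~\ref{P=bad}
and~\ref{P=turn} give $\EE\gamma\le e^{-cK}$. So the set
$Y^\infty=\bigcup_NY^N$ has $\EE\,\fr(Y^\infty)\le e^{-cK}$, with a smaller
$c$. By the maximal inequality again,
\begin{equation}\label{e=clear}
\PP(0\hbox{ is not $\eps$-clear of }Y^\infty)\le e^{-cK}.
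\end{equation}

\medskip\noindent{\bf Proof of Theorem~\ref{T=sea}:}
If $0$ is $\eps$-clear of $Y^\infty$, then (\ref{e=G}) gives
$\lambda_1(x_0,F)/n=\chi+O(\eps)$. Apply Markov's inequality to
(\ref{e=clear}), and replace $\eps$ by $\eps/C$.\eproof

\noindent{\bf Proof of Theorem~\ref{T=mean}:}
Where $\lambda_1(x_0,F)>0$, let $v$ be a solution in the unstable Oseledets
direction. By Birkhoff's theorem and shift invariance,
$$\frac1n\Lambda(\nu^{*n})=\EE\bigl[1_{\{\lambda_1>0\}}\log|Tf_1\,\hat v_0|\bigr].$$
Let $w$ be the solution started at $-n/8$. By Lemma~\ref{l=iid},
$\EE\log|Tf_1\,\hat w_0|=\chi$, and $|w_0|\ge|w_{-n/8}|$ with probability at
least $1-e^{-cn}$.

Suppose that $0$ is $\eps$-clear of $Y^\infty$, so that $\lambda_1>0$. Since
$v_{-l}\to0$ as $l\to\infty$, the minimum of $|v|$ on a long interval
$[-l,0]$ is attained before $-n/8$. Lemma~\ref{l=growth} gives
$|v_{-n/8}|\le e^{-\chi n/10}|v_0|$. As $\omega(v,w)$ is constant in time,
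the lines of $v_0$ and $w_0$ make an angle at most $Ce^{-\chi n/10}$,
outside an event of probability $e^{-cK}$. The logarithms above are
bounded and Lipschitz in the line. Hence
$|\Lambda(\nu^{*n})/n-\chi|\le Ce^{-cK}$, and the theorem follows after
decreasing $c$.\eproof

\section{Independence of past and future}\label{S=prod}

\noindent{\bf Proof of Proposition~\ref{P=prod}:}
Fix the word and a time, which we call $0$. Let $H^\pm\subset S^2$ be the
set of $x=x_0$ for which $0\in H_N^\pm$. We cover $H^+$ by strips along
stable curves and $H^-$ by strips along unstable curves, and compare
areas.

\step{Step 1: Growth.}
For $x\in H^+$, let $d=d(x)\ge n/4$ be the smallest length witnessing this,
and let $J=[0,d-1]$. A loop $[a,b]\subset J$ has $b-a\le\delta b$. So the
loops in $J$ that meet $[0,l]$ lie in $[0,2l]$. Since $0$ is uncrowded,
$|Y_J\cap[0,l]|\le3\delta l$ for every $l$.

Let $w$ be the solution that makes $0$ hyperbolic, with $|w_0|=1$. It grows
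on $[0,K^3]$, so by Lemma~\ref{l=growth} its minimum on $J$ is attained
before $K^3$. The same lemma shows that $w$ is $O(\eps)$-regular at $0$ on
$[0,d]$. Thus (\ref{e=reg}) is available for every $k\le d$.

For $x\in H^-$, the solution through $w_0^\perp$ plays the same role in
backward time. Its growth on $[-K^3,0]$ follows from preservation of area
and (\ref{e=norm}). Everything below about $H^+$ therefore has a backward
version.

\step{Step 2: Strips.}
For $x\in H^+$ and $i=1,2$, put
$$S_i(x)=\{y\mid{\rm dist}(x_l,y_l)\le i\,n^{-1}e^{-\chi l/2}
\hbox{ for }0\le l\le d\},\qquad
r(x)=\min_{0\le l\le d}\frac{e^{-\chi l/2}}{|w_l|}.$$
The minimum is attained at some $k\ge d/2$. Let $u$ be the solution with
$u_k=w_k^*$.

Work in exponential coordinates at the points $x_l$. Let $z_l$ be the
difference of two orbits starting in $S_2(x)$, or a solution along one such
orbit. Then $z_{l+1}=(A_{l,l+1}+O(n^{-1}e^{-\chi l/2}))z_l$. Variation of
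constants and (\ref{e=reg}) give, by induction on $l$,
\begin{equation}\label{e=gron}
|z_l|\le n^{O(\eps)}|w_l||z_0|\ \ (l\le d),\qquad
|\omega(z_l,u_l)-\omega(z_0,u_0)|\le n^{-1/2}|z_0|\ \ (l\le k).
\end{equation}
Taking $l=k$, we see that the difference $z_0$ of two points of $S_2(x)$
satisfies
\begin{equation}\label{e=thin}
|\omega(z_0,u_0)|\le r(x)+n^{-1/2}|z_0|.
\end{equation}

We also need the lower bound
\begin{equation}\label{e=thick}
\mu(S_1(x))\ge n^{-6}r(x).
\end{equation}
Let $\bar u$ be the solution with $\bar u_d=w_d^*$. Let $Q_l=Q_l(y_{l-1})$ be
the nonlinear part of $h_l$ in these coordinates. For $|b|\le n^{-3}$
consider the equations
$$y_l=\bar u_l\Bigl(b+\sum_{0<i\le l}\omega(w_i,Q_i)\Bigr)
-w_l\sum_{l<i\le d}\omega(Q_i,\bar u_i),\qquad0\le l\le d.$$
By (\ref{e=reg}), the right side is a contraction of the ball
$\max_le^{\chi l/2}|y_l|\le n^{-2}$. Its fixed point is an orbit with
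$\omega(w_0,y_0)=b$. By the first estimate in (\ref{e=gron}), applied
inductively, $y_0+aw_0\in S_1(x)$ whenever $|a|\le n^{-2}r(x)$. Fubini's
theorem gives (\ref{e=thick}).

\step{Step 3: Points of a strip see many loops.}
Let $[a,b]\subset[0,d]$ be a loop for $x$. Regularity gives
$G(a,b)\ge\chi(b-a)-O(\eps b)$, so $b-a=O(\eps b)$. For $y\in S_1(x)$, the
derivatives along $[a,b]$ at $x$ and at $y$ differ by at most
$e^{C(b-a)-\chi a/2}\le1$. Thus $G(a,b)\le\chi(b-a)/4+1$ along the orbit of
$y$. By (\ref{e=G}), the set $Y^N$ of this orbit fills at least a fraction
$1/C$ of $[a,b]$.

These intervals cover more than $\delta d$ times, and a subfamily with
overlap at most $2$ covers the same times. So $S_1(x)$ is contained in the
set $E$ of points for which $0$ is not $(\delta/C)$-clear of $Y^N$. The
maximal inequality gives $\mu(E)\le Cn\,y_N/\delta$.

\step{Step 4: Crossings.}
Choose a maximal disjoint family of strips $S_1(x)$, $x\in H^+$, greedily in
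order of increasing $d(x)$. By the triangle inequality, the corresponding
strips $S_2(x)$ cover $H^+$. By (\ref{e=thick}) and Step 3,
$\sum r(x)\le n^6\mu(E)$. Do the same with backward strips $S_i^-(x')$ for
$H^-$.

Suppose $S_2(x)\cap S_2^-(x')$ contains a point $y$ for which $0$ is
hyperbolic. By (\ref{e=reg}), there are unit vectors $z^\pm$ at $y$, at an
angle at least $n^{-O(\eps)}$, whose images at times $\pm K^3$ have norm at
most $1$. The second estimate in (\ref{e=gron}), with $l=K^3$, shows that
the line of $u_0$ is within $O(n^{-1/2})$ of that of $z^+$. Likewise, its
backward analogue for $x'$ is within $O(n^{-1/2})$ of $z^-$.

These two lines therefore make an angle at least $n^{-O(\eps)}$. By
(\ref{e=thin}) and its backward version, the intersection of the strips
has diameter at most $n(r(x)+r(x'))$. Say $r(x)\le r(x')$. By
(\ref{e=thin}), each line parallel to $w_0$ meets $S_2(x)$ in a set of
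diameter at most $2r(x)$. So the intersection has area at most
$Cn\,r(x)r(x')$.

Summing over pairs gives $\mu(H^+\cap H^-)\le Cn^{13}\mu(E)^2\le n^Cy_N^2$.
Now average over the $n$ choices of the time called $0$.\eproof

\section{Turns are rare}\label{S=turn}

In this section we prove Proposition~\ref{P=turn}. We restrict to suitable
curves in the space of points and words. Along such a curve, a turn forces
a function that has a pole at each fold to agree with a polynomial. This
can happen only on a small set.

\subsection{Smoothness along a curve}

Keep the $f_t$ fixed. Let $x_0$, a nonzero tangent vector $w_0$ at $x_0$,
and the rotations $g$ depend on a parameter $\xi$ in an interval around
$0$. Derivatives in $\xi$ are taken in the ambient Euclidean spaces. Put
$W_l=|w_l(0)|$.

\begin{lemma}\label{l=smooth}
Let $j\ge1$, $M\ge m$ and $\varrho_l=\eps(M+j-l)$. Assume that
\begin{itemize}
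\item[(a)] $\log(W_j/W_l)=\chi(j-l)+O(\varrho_l)$ for $0\le l\le j$;
\item[(b)] for $k=1,2,3$, the $k$th derivatives of $x_0$, $w_0/W_0$ and $g$
are at most $e^{-k\chi j+O(\varrho_0)}$;
\item[(c)] $|x_j'(0)|\le e^{O(\varrho_j)}$.
\end{itemize}
Then there is a number $\alpha$ such that
\begin{equation}\label{e=vel}
|x_l'(0)-\alpha w_l(0)|\le e^{-\chi j+O(\varrho_0)}\qquad(0\le l\le j).
\end{equation}
Moreover, for $|\xi|\le e^{-C\eps M}$, $0\le l\le j$ and $k=1,2,3$, we have
$|w_l|/W_l\in[1/2,2]$ and
\begin{equation}\label{e=der}
|x_l^{(k)}|+\frac{|w_l^{(k)}|}{W_l}+W_l|(w_l^*)^{(k)}|+W_l^2|\beta_l^{(k)}|
\le e^{-k\chi(j-l)+O(\varrho_l)}.
\end{equation}
The same holds in backward time.
\end{lemma}

\pf At $\xi=0$ write $x_l'=\alpha_lw_l+b_lw_l^*$. We have
$x_{l+1}'=A_{l,l+1}x_l'+O(|g'|)$, so $b_{l+1}-b_l=O(|g'|W_l)$. By (a) and
(b), $|b_l|/W_l\le e^{-\chi j+O(\varrho_0)}$. By (\ref{e=wr}),
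$|\alpha_{l+1}-\alpha_l|W_l$ obeys a bound of the same form. Summing from $l$
to $j$ proves (\ref{e=vel}) with $\alpha=\alpha_j$. With (c), this gives
$|x_l'(0)|\le e^{-\chi(j-l)+C\varrho_l}$.

Consider the largest interval around $0$ on which, for all $l$, $|x_l'|$ is
at most twice this bound and $|w_l|/W_l\in[1/2,2]$. On it, (\ref{e=norm})
gives $\|A_{i,l}\|\le e^{O(\varrho_i)}W_l/W_i$ for $i\le l$.

Extend the maps to a neighborhood of the sphere so that they are constant
along rays, and differentiate the recursions for $x_l$ and $w_l$. Each
derivative solves the linearized recursion, with a source made of
derivatives already estimated. Take them in the order $x''$, $x'''$, $w'$,
$w''$, $w'''$. The source for $x^{(k)}$ at time $i$, and its initial value
at $i=0$, are at most $e^{-k\chi(j-i)+O(\varrho_i)}$. For $w^{(k)}$ they are
at most $W_i$ times this. Hence
$$|x_l^{(k)}|\le\sum_{i\le l}e^{\chi(l-i)-k\chi(j-i)+O(\varrho_i)}\ \ (k\ge2),
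\qquad
\frac{|w_l^{(k)}|}{W_l}\le\sum_{i\le l}e^{-k\chi(j-i)+O(\varrho_i)}\ \ (k\ge1).$$
Both sums are geometric and dominated by $i=l$. The bounds for $w_l^*$ and
$\beta_l$ follow by the chain rule. Finally, the bounds on $x_l''$ and
$w_l'$ show that the interval considered cannot end within
$|\xi|\le e^{-C\eps M}$, for a suitable $C$.\eproof

\subsection{Marks}

Fix $d\ge n^9$ and put $D=n^{-4}d$. For each turn of depth $d$ at time $0$,
let $u$ and $Y$ be as in the definition. For $X\in\RR^3$ and
$z\in T_xS^2$ we have
\begin{equation}\label{e=pair}
\omega(X\times x,z)=X\cdot z.
\end{equation}
One of the three coordinate vectors $X$ satisfies
$|X\cdot u_0|\ge|u_0|/\sqrt3$. It suffices to treat each separately, so we
fix $X$ and consider only such turns. Let $w$ be the solution with
$w_0=X\times x_0$, and scale $u$ so that $\omega(w,u)=1$. Then $|u_0|$ and
$|w_0|$ are of order one.

Exchanging the roles of $u$ and $w$ in (\ref{e=wr}) gives
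$$1\le|u_t||w_t|\le C\sum_{k\in[0,t]}(|u_t|/|u_k|)^2.$$
With (\ref{e=turn}), this yields, for $|t|\le d$ and $k\in[0,t]$,
\begin{equation}\label{e=crude}
\log|w_t|=\chi|t|+O(\eps|t|+D),\qquad|u_t||w_t|\le e^{CD},\qquad
|u_t|\le e^{CD}|u_k|.
\end{equation}
Call a time {\em calm} if it is $\eps$-clear of $Y$. If $j$ is calm and
$|t|\le d$ is on the same side of $0$, the same two formulas give
\begin{equation}\label{e=calm}
\log\frac{|w_t|}{|w_j|},\ \ \log\frac1{|u_t||w_j|}\ =\
\chi(|t|-|j|)+O(K^2+\eps|t-j|).
\end{equation}

A {\em mark} of the turn is a pair $(j,j')$ of positive integers such that
\begin{itemize}
\item[(M1)] $j$ is a calm fold, $-j'$ is calm, and $j'$ is a multiple of
$\lfloor n/100\rfloor$;
\item[(M2)] $0.05\chi n\le\log(|w_j|/|w_{-j'}|)\le0.15\chi n$;
\item[(M3)] ${\rm dist}(j+j',n\ZZ)\ge0.3n$.
\end{itemize}
The last two conditions say that, at comparable depths, the two sides of
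the turn are using different factors of the word. From now on $T$ is a
number with $n^{-2}d/C\le T\le d/10$.

\begin{lemma}\label{l=marks}
Every turn has $q=\lfloor cT/n\rfloor$ marks $(j_a,j_a')$ in $[T/2,3T]^2$,
with both coordinates strictly increasing in $a$, and with
$|w_{j_{a+1}}|\ge e^n|w_{j_a}|$.
\end{lemma}

\pf The function $t\mapsto\log|w_t|$ has bounded increments. At most
$CD/\eps$ times are not calm. Remove from the real interval
$[\chi T,2\chi T]$ all numbers within $Cn$ of a value of $\log|w_t|$ at such
a time. At least half of the length remains. Choose $q$ remaining numbers
$y$, spaced by a large constant times $n$.

For each $y$, (\ref{e=crude}) provides $l^\pm\in[0.9T,2.1T]$ with
$\log|w_{\pm l^\pm}|=y+O(1)$. All times within $n$ of $\pm l^\pm$ are calm.
By (\ref{e=calm}), $\log|w_{\pm(l^\pm+k)}|=y+\chi k+O(\eps n)$ for
$|k|\le n$. Choose $0\le k\le n/2$ so that $l^++l^-+2k$ is within $2$ of
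$n/2$ modulo $n$. By (G2) there is a fold $j$ in
$[l^++k,l^++k+n/100]$. Take for $j'$ a multiple of $\lfloor n/100\rfloor$
within $n/100$ of $l^-+k-n/10$. Then $(j,j')$ is a mark. The last
assertions follow from the spacing and (\ref{e=calm}).\eproof

\subsection{A pole is not a polynomial}

A {\em test curve} is a curve $s\mapsto(x_0(s),g(s))$, with the $f_t$
fixed, whose first three derivatives are at most $e^{CD}$. Its parameter
interval has length between $e^{-CD}$ and $C$. Along it we take
$w_0=X\times x_0$. We consider a set $Z$ of parameters in the middle half
of the interval, at each of which $0$ is a turn as above. We assume that
for each $s\in Z$ there is $\alpha(s)\ge e^{-\eps T}$ with
\begin{equation}\label{e=speed}
\tfrac12\alpha|w_j|\le|dx_j/ds|\le2\alpha|w_j|\qquad(T/2\le j\le3T).
\end{equation}

Fix $j$ in this range, and let $Z_j\subset Z$ be the set where $j$ is a calm
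fold. Given a base point $s_0\in Z_j$, use the variable
$\xi=|dx_j/ds(s_0)|\,(s-s_0)$. Call $\{|\xi|\le\rho\}$ the {\em window},
where $\rho=n^{-C_1\eps}$ and $C_1$ is a large constant. At a point of $Z_j$
define $\phi$ by
\begin{equation}\label{e=phi}
\frac1\phi=\tau_j|w_j|^2,\qquad\hbox{so that}\qquad
u_j=\frac1{|w_j|}\Bigl(\hat w_j^\perp+\frac1\phi\,\hat w_j\Bigr).
\end{equation}

\begin{lemma}\label{l=pole}
Lemma~\ref{l=smooth} applies on the window, with $M=m$. The points of $Z_j$
in the window satisfy $|\xi|\le C\eta$ and $\eta/C\le|\phi|\le C\eta$. For
every polynomial $Q$ of degree at most $2$, those among them at which
\begin{equation}\label{e=match}
|1/\phi-Q(\xi)|\le n^{1/10}
\end{equation}
are covered by three intervals of length $C\eta^{6/5}$.
\end{lemma}

\pf Write $L=K^3$.

\step{Step 1: The past of the fold.}
At a point of $Z_j$, let $\tilde w$ be the solution started at $j-K^4$. By
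(\ref{e=calm}) and (F1), both $w$ and $\tilde w$ grow by a factor at least
$e^{\chi K^4/3}$ between $j-K^4$ and any $t\in[j-K^4/2,j]$. Since
$\omega(w,\tilde w)$ is constant, their lines agree to within $e^{-cK^4}$ at
these times. So hypothesis (a) of Lemma~\ref{l=smooth} follows from (F1) for
$j-l\le K^4/2$, and from (\ref{e=calm}) for the other $l$. Hypothesis (b)
follows from (\ref{e=crude}) and (\ref{e=speed}), since $D\le\eps j$.
Hypothesis (c) holds by the choice of $\xi$.

At $\xi=0$, iterate (\ref{e=ang}) over the last $K^4$ steps, using
(\ref{e=vel}) and (\ref{e=der}). Up to errors $e^{-cK^4}$ and a common sign,
$x_j$ has velocity $\hat w_j$ and $\hat w_j$ has angular velocity
$\kappa(w)$. By (\ref{e=curv}) and the agreement of lines, we may replace $w$
by $\pm\tilde w$ in this statement.

\step{Step 2: The future of the fold.}
Along the window let $v$ be the solution with $v_j=\hat w_j^\perp$, and put
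$\sigma_k(\xi)=\sum_{j\le t<j+k}\beta_t^v$. Errors of size $e^{-cK^4}$ are
negligible over $L$ steps. So Step 1 and (F4) give
$|\sigma_L'(0)|\ge c_0/2$. Likewise, at every point of $Z_j$, the solution
$v$ is $2\eps$-regular at $j$ on $[j,j+L]$ and
$\eta/2\le|\sigma_L|\le3\eta$.

At such a point $|u_{j+L}|\le|u_j|$, by (\ref{e=calm}). The vector $u_j$ is a
multiple of $v_j^*-\phi v_j$. So (\ref{e=wr}), applied to $v$, gives
$|\phi-\sigma_L||v_{j+L}|\le(1+\phi^2)^{1/2}$. Hence
$\eta/C\le|\phi|\le C\eta$, and
\begin{equation}\label{e=tail}
|\phi-\sigma_k|\le e^{-2\chi k+O(\eps)(m+k)}\qquad(k\le L/10).
\end{equation}

\step{Step 3: $\phi$ is nearly affine on $Z_j$.}
For $1\le k\le L$, apply Lemma~\ref{l=smooth} to $v$ on $[j,j+k]$, with
$M=m+k$ and the variable $e^{\chi k}\xi$. Its hypotheses follow from the
regularity of $v$, from (\ref{e=reg}), and from (\ref{e=der}) at time $j$.
We obtain
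$$|(\beta_{j+k}^v)'(0)|\le e^{-\chi k+O(\eps)(m+k)},\qquad
|\sigma_k''(\xi)|\le e^{O(\eps)(m+k)}\ \hbox{ for }\
|\xi|\le e^{-\chi k-C\eps(m+k)}.$$
Given a point $\xi$ of $Z_j$ in the window, put $r=\max(|\xi|,\eta)$ and
choose $k$ with $e^{-\chi k}=r^{0.9}$, up to a bounded factor. If $C_1$ is
large, the second bound holds between $0$ and $\xi$. The first bound gives
$|\sigma_k'(0)-\sigma_L'(0)|\le e^{-\chi k+O(\eps)(m+k)}$. By Taylor's
formula and (\ref{e=tail}),
$$|\phi(\xi)-\ell(\xi)|\le n^{O(\eps)}r^{1.7},\qquad
\ell(\xi)=\phi(0)+\sigma_L'(0)\xi.$$
For large $C_1$ the right side is $o(r)$. Since $|\phi|\le C\eta$ and
$|\sigma_L'(0)|\ge c_0/2$, we conclude that $|\xi|\le C\eta$. Then
$|\phi-\ell|\le\eta^{1.6}$.

\step{Step 4: The polynomial.}
Where (\ref{e=match}) holds we have $|Q|\le C/\eta$, so $P=\ell Q-1$
satisfies $|P|\le C\eta^{0.6}$. The polynomial $P$ has degree at most $3$,
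and it equals $-1$ at the zero of $\ell$, which lies in $|\xi|\le C\eta$.
The set $\{|P|\le C\eta^{0.6}\}$ meets $|\xi|\le C\eta$ in at most three
intervals. Lagrange interpolation on one of them, of length $\theta$, gives
$1\le C\eta^{0.6}(\eta/\theta)^3$. So $\theta\le C\eta^{6/5}$.\eproof

\begin{lemma}\label{l=curve}
Suppose that, for every $s_0\in Z$ and every mark $(j,j')\in[T/2,3T]^2$ of
$s_0$, there is a polynomial $Q$ of degree at most $2$ such that
(\ref{e=match}) holds at all points of $Z$ in the window that have this
mark. Then $Z$ has length at most $e^{-cT/n}$.
\end{lemma}

\pf The sequence of marks in Lemma~\ref{l=marks} can be chosen in at most
$$\binom{3T}{q}\,2^{400T/n}\le(Cn)^q$$
ways. Fix one, and let $Z'\subset Z$ be the set of points that have it. For
$s\in Z'$, let $r_a(s)=\rho/|dx_{j_a}/ds|$ be the radius of the window for
$j_a$. Put
$$p_a=\sup_{s\in Z'}|Z'\cap B(s,r_a(s))|/r_a(s),$$
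using outer measure. By Lemma~\ref{l=pole}, $Z'\cap B(s,r_a(s))$ is covered
by three intervals of length $\theta r_a(s)$, where
$\theta=n^{-1.05}\ge C\eta^{6/5}/\rho$. For $s'$ in this set,
(\ref{e=der}) gives $r_a(s')\le2r_a(s)$. So $r_{a+1}(s')\le\theta r_a(s)$, by
(\ref{e=speed}) and Lemma~\ref{l=marks}.

By Vitali's lemma, the set is covered by balls $B(s',r_{a+1}(s'))$ whose
fifths are disjoint. Their radii sum to at most $C\theta r_a(s)$. Hence
$p_a\le C\theta p_{a+1}$. In the same way $|Z'|\le Cp_1$, and $p_q\le2$.
Altogether $|Z|\le C(Cn)^q(C\theta)^{q-1}\le e^{-q}$.\eproof

It remains to find test curves on which (\ref{e=match}) holds. For
$i\in\ZZ/n\ZZ$ define the {\em Melnikov vector}
$$\CM_i=\sum_{|t|\le d,\ t\equiv i}u_t\ \in\RR^3.$$
It measures how fast the two sides of the turn move apart when $g_i$ is
varied. Put $D_1=n^{-2}d$. We distinguish two cases.

\subsection{The case of small Melnikov vectors}

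\begin{prop}\label{P=small}
The turns with $|\CM_i|\le e^{-D_1}$ for all $i$ have probability at most
$e^{-cd/n^3}$.
\end{prop}

\pf Fix the word, and let $x_0(s)$ be the rotation of a point about the
axis $X$ by the angle $s$. These rotations preserve $\mu$. So it suffices to
bound the length of the set $Z$ of such turns on each circle, traversed
twice to make it a test curve. Here $dx_t/ds=w_t$, so (\ref{e=speed}) holds
with $\alpha=1$. Take $T=D_1/C$, with $C$ so large that
$|w_j|\le e^{D_1/2}$ for $j\le3T$.

Let $s_0$ have the mark $(j,j')$, and consider the points of its window with
the same mark. We show that, in the sum defining $\CM_j$, all the terms
other than $u_j$ add up to a polynomial in $\xi$ of degree at most $2$, with
an error at most $e^{-cn}/W_j$. As before, $W_t$ is $|w_t|$ at the base point.

For $0\le t\le j-n$, write
$$u_t=U_t+\tau_jw_t,\qquad U_t=w_t^*-w_t\sum_{t\le l<j}\beta_l.$$
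The function $U_t$ is defined on the whole window. By (\ref{e=der}) and
Leibniz's rule,
$$|U_t'''|\le e^{O(\varrho_t)}\Bigl(W_t^{-1}e^{-3\chi(j-t)}
+W_t\sum_{t\le l<j}W_l^{-2}e^{-3\chi(j-l)}\Bigr)
\le W_j^{-1}e^{-\chi(j-t)+O(\varrho_t)}.$$
Since $|\tau_j|\le C\eta^{-1}W_j^{-2}$, the term $\tau_jw_t$ is at most
$C\eta^{-1}$ times the last expression. Replacing $U_t$ by its Taylor
polynomial and summing over $t$ gives an admissible error. The terms with
$t\ge j+n$ sum to at most $e^{-cn}/W_j$, by (\ref{e=calm}).

For negative times, apply Lemma~\ref{l=smooth} backward on $[-j',0]$, with
$M=n$ and the variable $W_{-j'}(s-s_0)$. Its hypotheses follow from
(\ref{e=calm}). By (M2), the range on which it applies contains the window.
By (M3), every negative $t\equiv j$ is at distance at least $0.3n$ from
$-j'$. At the marked points $|\tau_{-j'}|\le e^{O(K^2)}W_{-j'}^{-2}$, by
(\ref{e=calm}). The argument of the last paragraph, with $-j'$ in place of
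$j$, now gives a polynomial and an error at most
$$W_{-j'}^{-1}e^{-0.3\chi n+O(\eps n)}\le e^{-cn}/W_j,$$
where we used (M2) again.

As $W_j|\CM_j|\le e^{-D_1/2}$, the vector $W_ju_j$ is itself within $e^{-cn}$
of a polynomial of degree at most $2$. Take its scalar product with
$\hat w_j(0)$. On $|\xi|\le C\eta$, (\ref{e=der}) gives
$|w_j-w_j(0)|\le n^{O(\eps)}\eta W_j$. So by (\ref{e=phi}) the product is
$1/\phi$ up to an error $n^{O(\eps)}$. This is (\ref{e=match}), and
Lemma~\ref{l=curve} applies.\eproof

\subsection{The case of a large Melnikov vector}

\begin{prop}\label{P=large}
The turns with $|\CM_i|>e^{-D_1}$ for some $i$ have probability at most
$e^{-cd/n}$.
\end{prop}

\pf At the cost of a factor $9n$, we may fix $i$ and coordinate vectors
$X'$, $X''$, and consider only turns with
$$|X'\cdot\CM_i|\ge e^{-D_1}/2,\qquad|X''\cdot w_{-d}|\ge|w_{-d}|/2.$$
Let $(s,p)$ act by rotating $x_0$ about $X$ by the angle $s$, and by
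composing $g_i$ on the left with the rotation about $X'$ by the angle $p$.
This action of the $2$-torus preserves $\PP$. So it suffices to bound the
area of the set $\mathcal Z$ of these turns in the torus, for each orbit of
the action. We use the level curves of
$$\Phi(s,p)=X''\cdot x_{-d},\qquad\partial_s\Phi=X''\cdot w_{-d}.$$
Along them the past of the turn varies smoothly, while its future varies
rapidly. Take $T=d/10$.

\step{Step 1: The level curves are test curves.}
Fix a point of $\mathcal Z$. Regard $s,x_{-1},\dots,x_{-d}$ as unknowns,
subject to the orbit equations and to $\Phi={\rm const}$, with $p$ as a
parameter. The linearized problem is
$$z_t=A_{t-1,t}z_{t-1}+e_t\quad(-d<t\le0),\qquad z_0\in\RR w_0,\qquad
X''\cdot z_{-d}=e.$$
Write $z_t=a_tw_t+b_tu_t$. Then
$$b_t=-\sum_{t<l\le0}\omega(w_l,e_l),\qquad
a_t=a_{-d}+\sum_{-d<l\le t}\omega(e_l,u_l),$$
and the last boundary condition determines $a_{-d}$. By (\ref{e=crude}), and
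since $d\le e^D$, the solution operator has norm at most $e^{CD}$ in the
maximum norm.

In exponential coordinates the equations have bounded $C^3$ norm,
independently of $d$. By the implicit function theorem, the level set
contains a graph over a $p$-interval of length $e^{-CD}$, centered at our
point. Along it, the first three $p$-derivatives of $s$ and of all $x_t$,
$-d\le t\le0$, are at most $e^{CD}$. This is a test curve, with parameter
$p$.

Let $W_t$ be $|w_t|$ at the center. As long as $|w_t|/W_t\in[1/2,2]$ for
$-d\le t\le0$, (\ref{e=norm}) and (\ref{e=crude}) give
$\|A_{l,t}\|\le e^{CD}W_t/W_l$ for $t\le l\le0$. Variation of constants then
gives $|w_t^{(k)}|\le e^{CD}W_t$ for $k\le3$. After increasing the constant in
the length of the interval, these bounds therefore hold along the whole
curve, and $\partial_s\Phi$ varies by at most a factor $2$ on it. Moreover,
$\tilde\tau=\sum_{-d\le t<0}\beta_t$ has its first three derivatives bounded
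by $e^{CD}$.

\step{Step 2: The speed in the future.}
Let $Z$ be the part of $\mathcal Z$ in the middle half of this curve. At a
point of $Z$, write $dx_t/dp=a_tw_t+b_tu_t$, using the solution $u$ of that
point. The recursion for $dx_t/dp$ has source $X'\times x_t$ at the times
$t\equiv i$, and no source at other times. By (\ref{e=pair}), $a_t$ increases
by $X'\cdot u_t$ at those times. For $T/2\le j\le3T$, Step 1 and
(\ref{e=crude}) give
$$|a_j-X'\cdot\CM_i|\le e^{CD}\Bigl(|u_{-d}|+\sum_{j<t\le d}|u_t|\Bigr)
\le e^{-\chi T/4}.$$
Also $b_0=0$, so $|b_ju_j|\le e^{CD}$. Since $D$ and $D_1$ are $o(T)$,
(\ref{e=speed}) holds with $\alpha=|X'\cdot\CM_i|$.

\step{Step 3: The polynomial.}
At the points of $Z$, (\ref{e=wr}) gives
$$\tau_j=\tau_{-d}+\tilde\tau+\sum_{0\le l<j}\beta_l,\qquad
|\tau_{-d}|\le|u_{-d}|/|w_{-d}|\le e^{-\chi d}.$$
Now take a base point with the mark $(j,j')$, and let $W_t$ and $\xi$ refer to
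it. Since $j\le0.3d$, we have $W_j^2|\tau_{-d}|\le1$. The third
$\xi$-derivative of $\tilde\tau$ is at most $e^{-3\chi j+O(\eps j)}\le W_j^{-2}$.
By (\ref{e=der}), that of $\sum_l\beta_l$ is at most
$$\sum_{l<j}W_l^{-2}e^{-3\chi(j-l)+O(\varrho_l)}\le n^{O(\eps)}W_j^{-2}.$$
So $W_j^2\tau_j$ is within $n^{O(\eps)}$ of a polynomial of degree at most $2$.
On $|\xi|\le C\eta$ it is also within $n^{O(\eps)}$ of $1/\phi$, by
(\ref{e=phi}) and (\ref{e=der}). Thus (\ref{e=match}) holds, and
Lemma~\ref{l=curve} gives $|Z|\le e^{-cd/n}$.

\step{Step 4: Integration.}
On $\{\partial_s\Phi\ne0\}$, area is the integral over the values of $\Phi$ of
the measures $dp/|\partial_s\Phi|$ on the level curves. We have shown that
every point of $\mathcal Z$ is the center of an arc of its level curve in
which $\mathcal Z$ has relative measure at most $e^{CD-cd/n}$. A compact
subset of $\mathcal Z$ in one level is covered by finitely many such arcs
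with overlap at most $2$. Hence $\mathcal Z$ has relative area at most
$2e^{CD-cd/n}$. Since $D=n^{-4}d$, the proposition follows.\eproof

\noindent{\bf Proof of Proposition~\ref{P=turn}:}
Add the bounds of Propositions~\ref{P=small} and~\ref{P=large} over the three
choices of $X$, and decrease $c$. This also completes the proofs of
Theorems~\ref{T=mean} and~\ref{T=sea}.\eproof

\section{Discussion}\label{S=disc}

The aim of \cite{BPSW,LSSW} was to find a kind of richness under which a
positive random exponent forces positive deterministic exponents. On the
sphere, invariance under rotations together with sufficiently many
convolutions is such a property, for every $C^4$ map that is not a
rotation. The rotations enter the proof in three ways.
\begin{itemize}
\item They make the tangent directions independent within one period. This
gives the value of the exponent and the small frequency of bad times.
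\item They produce folds. The only property of the map needed for this is
that it bends some great circle.
\item They act differently on the two sides of a turn, because one side reads
the word forward and the other reads it backward. This is condition (M3),
and it is what makes the Melnikov vectors large.
\end{itemize}

The proof of Theorem~\ref{T=mean} also shows that the law of the unstable
direction, averaged over the word, converges weakly to Liouville measure on
the projective bundle. In \cite[Section 8]{LSSW} the analogous statement is
proved for strong twists in the presence of noise.

Several things are not proved here. The number of convolutions depends on
$\nu$, and by the weak twists of \cite{LSSW} it cannot always be one if an
inequality with a fixed constant is wanted. Our argument does not decide
whether $\Lambda(\nu)>0$ for every single coset $SO(3)f$. It does not give the
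sign of the error in Theorem~\ref{T=mean}, and the exponent $1/100$ has not
been optimized. Finally, we make no claim that the set with positive
exponent is a single ergodic component.

\end{document}
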